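\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Aging in the East model in higher dimensions]{Aging and anomalous coarsening\\ in the East model in higher dimensions}
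\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the East model on $\bbZ^d$, $d\ge2$, after a quench from a product measure to a small equilibrium density $q$ of vacancies. At all times up to $T_{\rm rel}^{1-\e}$, where $T_{\rm rel}$ is the relaxation time, we prove that the distance from a given site to the nearest vacancy equals an explicit length $L(t)$, up to powers of $\log L(t)$. For $\log t\ll\log T_{\rm rel}$ this is the anomalous coarsening law of Sollich and Evans, which therefore holds in every dimension. At later times it receives an entropic correction depending on $d$. We also prove that the system ages over the whole time window, with a memory time $s^{1+o(1)}$ at age $s$, and that the density of vacancies reaches equilibrium only at time $T_{\rm rel}^{1+o(1)}$. At times polynomial in $1/q$ the density is a staircase function. The one dimensional theory rests on a renewal structure which is lost for $d\ge2$. We replace it by a dual process and a two-sided comparison inequality, which supplies a form of monotonicity although the model is not attractive.

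\medskip\noindent
\textit{Mathematics Subject Classification: 60K35, 82C20.}

\noindent
\textit{Keywords: kinetically constrained models, non-equilibrium dynamics, coarsening, aging, duality.}
\end{abstract}

\maketitle

\section{Introduction}

Kinetically constrained models are spin systems with a trivial equilibrium and a very slow dynamics, designed to mimic liquids near the glass transition \cite{RS,HT}. Each site of a lattice is filled or empty. When a prescribed set of its neighbors is empty, a site is resampled at rate one and becomes empty with probability $q$. Small $q$ corresponds to low temperature.

In the East model on $\bbZ^d$ \cite{JE,BG} the site $x$ can be updated if at least one of $x+e_1,\dots,x+e_d$ is empty. With $\theta=\log_2(1/q)$, its relaxation time is $2^{(1+o(1))\theta^2/2d}$ \cite{AD,CMRT,CFM16}. A system prepared at high temperature and suddenly cooled thus stays out of equilibrium for a very long time, and the basic problem is to describe it during that time.

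For $d=1$ Sollich and Evans \cite{SE99,SE03} predicted that the excess vacancies disappear in a hierarchical order, and that the distance between the remaining ones grows like $t^{1/\theta}$. Faggionato, Martinelli, Roberto and Toninelli \cite{FMRT} proved this at times $q^{-k}$ with $k$ fixed, together with plateaux, aging and a scaling limit. Chleboun, Faggionato and Martinelli \cite{CFM14} then separated the time scales of domains of length $q^{-\gamma}$, $\gamma<1$. For $d\ge2$ there are results on relaxation times \cite{CFM16}, on convergence to equilibrium as $t\to\infty$ \cite{CFM15,Mar}, and on fronts and cutoff \cite{CoM,CaM}. To our knowledge the coarsening that follows a quench has not been described rigorously in any dimension $d\ge2$.

Let us explain what one should expect. In order to act at distance $2^n$, a vacancy has to create $n$ further vacancies, at geometrically decreasing distances from one another. The cost is $q^n$ and the number of choices is about $2^{dn^2/2}$. This suggests the following picture.
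\begin{enumerate}[(i)]
\item Up to time $t$ a vacancy can act at distance $L(t)=2^n$, where $n\theta-dn^2/2=\log_2t$.
\item Of two vacancies closer than $L(t)$, one lying well to the East of the other, at most one is left at time $t$.
\item The regions free of vacancies have size $L(t)$. They keep their shape until $L$ has grown appreciably, so the system ages.
\end{enumerate}
Points (i) and (ii) are within reach of the methods of \cite{CFM16,CoM}. The difficulty is that they do not imply (iii). A vacancy may be removed by a second one, which is then removed by a third, and so on. If such chains were typically long, regions much larger than $L(t)$ would be cleared. For $d=1$ a surviving vacancy cuts the line in two, the vacancies form a renewal process, and the resulting coalescence process can be solved exactly \cite{FMRT2}. For $d\ge2$ a vacancy separates nothing. Moreover the model is not attractive, so it is not even clear that removing vacancies slows the dynamics down.

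In this paper we prove (iii) in every dimension and over the whole time window in which the system is out of equilibrium (Theorem \ref{th:coarsening}). We also establish aging (Theorem \ref{th:aging}) and plateau behavior (Theorem \ref{th:plateau}). Behind these statements is a result valid for every initial configuration: each initial vacancy has a surviving one at distance at most $L(t)(\log L(t))^C$ (Theorem \ref{th:survival}). Its proof relies on a comparison with a dual process (Theorem \ref{th:comparison}). The comparison shows that the rate at which a vacancy is removed is essentially an increasing function of the set of surviving vacancies. A vacancy of age $s$ is therefore removed at a rate not much larger than $1/s$, and long chains cannot form.

Unlike \cite{FMRT}, we do not obtain a limit law. We also locate the density of vacancies only between $L(t)^{-d}$ and $L(t)^{-1}$. The reason is discussed in Section \ref{sec:ext}.

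\tableofcontents

\section{The East process: definition and main results}

Throughout, $d\ge2$, $q\le1/2$, $p=1-q$ and $\theta=\log_2(1/q)$. For $x\in\bbZ^d$ we set $|x|=\sum_i|x_i|$, and we call $\sum_ix_i$ the \emph{level} of $x$. The \emph{East neighbors} of $x$ are $x+e_1,\dots,x+e_d$. We write $x\preceq y$ if $y-x\in\bbZ_+^d$, and $x\prec y$ if in addition $x\neq y$. We also set
\[
S_r=\{v\in\bbZ_+^d:\ |v|\le r\},\qquad\text{so that }|S_r|\le(r+1)^d .
\]
A configuration is an element $\s$ of $\{0,1\}^{\bbZ^d}$, and $\cZ(\s)$ is the set of its \emph{zeros} (vacancies). Let $\pi$ be the product measure under which each site is a zero with probability $q$. We denote by $\pi_B$ and $\Var_B$ the mean and the variance with respect to the variables in $B$. The East process $(\s_t)_{t\ge0}$ has generator
\[
\cL f=\sum_x c_x\,(\pi_xf-f),\qquad c_x(\s)=1-\prod_{i=1}^d\s(x+e_i),
\]
and is reversible with respect to $\pi$. Its law is $\bbP_\s$ or $\bbP_Q$, according to whether it starts from a configuration $\s$ or from a distribution $Q$.

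\subsection{Graphical construction}
Each site $x$ carries a Poisson clock of rate one and a sequence of coins, equal to $0$ with probability $q$, all independent. A ring at $x$ is \emph{legal} if $c_x=1$ at that time, and then $\s(x)$ takes the value of the corresponding coin. A set which contains the East neighbors of all its sites evolves autonomously. The same construction defines the process in a finite set, with the values outside prescribed by a deterministic piecewise constant trajectory.

\begin{definition}
Let $\tau_x$ be the time of the first legal ring at $x$, and let
\[
A_t=\{x\in\cZ(\s_0):\ \tau_x>t\}.
\]
The elements of $A_t$ are the \emph{old} zeros at time $t$. The other zeros of $\s_t$ are \emph{new}.
\end{definition}

The set $A_t$ decreases with $t$, and $\tau_x$ does not depend on $\s_0(x)$. New zeros are rare, as already observed in \cite{FMRT}.

\begin{Lemma}\label{lem:new}
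For any initial and boundary condition, and conditionally on all the clocks, $k$ given sites are all new zeros at time $t$ with probability at most $q^k$.
\end{Lemma}
\begin{proof}
Let $y$ be one of these sites with minimal level. The coins at $y$ affect neither the other $k-1$ sites nor the legality of the rings at $y$. For $y$ to be a new zero, the coin of its last legal ring must be $0$. The claim follows by induction.
\end{proof}

\subsection{Time and length scales}
Set
\[
T_*=2^{\theta^2/2d},\qquad F(n)=n\theta-\frac d2\,n^2 .
\]
By \cite{CFM16} the relaxation time is $T_*^{1+o(1)}$ as $q\downarrow0$. We use this fact only to interpret our results. For $1\le t\le T_*$ let $n(t)\in[0,\theta/d]$ solve $F(n)=\log_2t$, and let
\[
L(t)=2^{n(t)},\qquad n(t)=\frac{\theta-\sqrt{\theta^2-2d\log_2t}}{d}.
\]
Thus $L(t)=t^{(1+o(1))/\theta}$ if $\log t=o(\theta^2)$, while $L(T_*)=q^{-1/d}$ is the distance between zeros in equilibrium. For $t\le T_*^{1-\e}$ we have
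\begin{equation}\label{eq:slope}
F'(n(t))=\theta-d\,n(t)\ge\sqrt\e\,\theta,\qquad\text{that is,}\qquad qL(t)^d\le q^{\sqrt\e}.
\end{equation}

\subsection{Main results: coarsening, aging and plateau behavior}
Fix $\alpha\in(0,1)$ and let $Q$ be the product measure under which each site is a zero with probability $\alpha$. Other initial laws are considered in Section \ref{sec:ext}. Let $X_t$ be the zero of $\s_t$ closest to the origin, ties being broken by a fixed rule, and set
\[
D_t=|X_t|,\qquad \rho(t)=\bbP_Q(\s_t(0)=0).
\]
Unless stated otherwise, constants depend only on $d$, $\alpha$ and $\e$, and $C$ may change from line to line.

\begin{Theorem}[Coarsening]\label{th:coarsening}
For every $\e\in(0,1)$ there are $C,n_0,q_0>0$ such that, if $q\le q_0$, $t\le T_*^{1-\e}$ and $n:=n(t)\ge n_0$, then
\begin{enumerate}[(i)]
\item $\bbP_Q\bigl(n^{-C}L(t)\le D_t\le n^{C}L(t)\bigr)\ge1-3/n$;
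\item $n^{-C}L(t)^{-d}\le\rho(t)\le n^{C}L(t)^{-1}$.
\end{enumerate}
Moreover the density reaches equilibrium at time $T_*^{1+o(1)}$:
\begin{equation}\label{eq:equil}
\lim_{q\downarrow0}\ \inf_{t\le T_*^{1-\e}}\frac{\rho(t)}q=\infty,\qquad
\lim_{q\downarrow0}\ \sup_{t\ge T_*^{1+\e}}\Bigl|\frac{\rho(t)}q-1\Bigr|=0 .
\end{equation}
\end{Theorem}

The next theorem says how long the pattern seen at time $s$ is remembered. For $s\le t$ let $\Pi(s,t)$ be the $\bbP_Q$-probability that the site $X_s$ remains a zero throughout $[s,t]$.

\begin{Theorem}[Aging]\label{th:aging}
Let $s=s(q)\le T_*^{1-\e}$ be such that $n(s)\to\infty$ as $q\downarrow0$. Then, for every $\kappa>0$,
\[
\lim_{q\downarrow0}\Pi\bigl(s,\,s+s\,\theta^{-5}\bigr)=1,\qquad
\lim_{q\downarrow0}\Pi\bigl(s,\,s^{1+\kappa}\bigr)=0 .
\]
\end{Theorem}

Finally we consider the time scales of \cite{FMRT}.

\begin{Theorem}[Plateau behavior]\label{th:plateau}
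Fix $\e\in(0,1/2)$. For $k\in\bbZ_+$ let $t_k^\pm=q^{-k\mp\e}$ and $\rho_k=\rho(t_k^+)$. Then, for each $k$ and as $q\downarrow0$,
\begin{enumerate}[(i)]
\item $\sup\{|\rho(t)-\rho_k|:\ t_k^+\le t\le t_{k+1}^-\}\to0$;
\item $\liminf(\rho_k-\rho_{k+1})>0$;
\item $(k+2)^{-C}2^{-dk}\le\liminf\rho_k\le\limsup\rho_k\le(2^k+1)^{-1}$.
\end{enumerate}
\end{Theorem}

\begin{remark}
For $s\le t$ the probability that $\s_s(0)=\s_t(0)=0$ lies between $\bbP_Q(0\in A_t)\ge\rho(t)-q$ and $\rho(t)$. Hence
\[
\bigl|\Cov_Q(\s_s(0),\s_t(0))-\rho(t)(1-\rho(s))\bigr|\le q .
\]
So the above results on $\rho$ also describe the two-time autocorrelation. In particular it has plateaux in both variables and is not a function of $t-s$.
\end{remark}

\section{A dual process and the East process}\label{sec:dual}

\subsection{The dual process}
The \emph{dual process} $(\xi_t)_{t\ge0}$ is a Markov chain on finite subsets of $\bbZ^d$. Each $w\in\xi_t$ rings at rate one. When it rings it \emph{touches} its $d$ East neighbors: each of them is independently put in the set with probability $q$ and out of it with probability $p$, whatever its previous state. The chain is dominated by a branching process, so it does not explode.

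Let $\widehat\bbP$ be its law started from $\{0\}$, and let $W_t$ be the set of sites touched up to time $t$. The origin is never touched. For $Z\subset\bbZ^d$ we define
\[
H_t(x,Z)=\widehat\bbP\bigl((x+W_t)\cap Z\ne\emptyset\bigr),\qquad
\delta(t,r)=\widehat\bbP(W_t\not\subset S_r).
\]
Clearly $H_t(x,Z)\le t$, and $H_t(x,Z)$ is increasing in $t$ and in $Z$. As in Lemma \ref{lem:new}, a site other than the origin belongs to $\xi_t$ with probability at most $q$. By the Markov property at time $t$,
\begin{equation}\label{eq:doubling}
H_{2t}(x,Z)\le2H_t(x,Z)+\widehat\bbP(\xi_t\ne\{0\})\le2H_t(x,Z)+\delta(t,r)+q|S_r| .
\end{equation}

The link with the East process is the following identity. The duality function in its proof is of the type used for one-spin facilitated and branching--annihilating systems, see \cite{SL,JMS}.

\begin{Lemma}[Collision formula]\label{lem:collision}
Let $r\ge0$ and $B\subset(x+S_r)\setminus\{x\}$. Consider the East process in $V=(x+S_r)\setminus B$, started with no zeros in $V\setminus\{x\}$. Suppose that the sites of $B$ are frozen at $0$ and that those of $\partial=x+(S_{r+1}\setminus S_r)$ follow a given trajectory $\omega$. Say that the dual process started from $\{x\}$ \emph{collides} if, at some time $s\le t$, it touches a site of $B$ or a site $y\in\partial$ with $\omega_{t-s}(y)=0$. Then the probability of $\{\tau_x\le t\}$ equals the probability of a collision.
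\end{Lemma}
\begin{proof}
Let $\phi(1)=1$ and $\phi(0)=-p/q$, so that $\phi$ has mean zero under $\pi$. For $\s\in\{0,1\}^V$ and $\xi\subset V$ set $\Phi(\s,\xi)=\prod_{w\in\xi}\phi(\s(w))$. Let $b_s(w)$ be the product of the values at time $s$ of the East neighbors of $w$ outside $V$, and let $N_w$ be the set of its East neighbors in $V$. The East generator at time $s$ satisfies
\begin{equation}\label{eq:duality}
\cL_s\Phi(\cdot,\xi)(\s)=\sum_{w\in\xi}\Bigl(b_s(w)\prod_{v\in N_w}\s(v)-1\Bigr)\Phi(\s,\xi).
\end{equation}
Let $\widehat\cL_s$ generate the dual process restricted to $V$ and killed when a site $w\in\xi$ with $b_s(w)=0$ rings. Resampling $v$ replaces its factor in $\Phi$ by $p+q\phi(\s(v))=\s(v)$. Since $\s(v)\phi(\s(v))=\s(v)$, this amounts to multiplying $\Phi$ by $\s(v)$. Hence $\widehat\cL_s\Phi(\s,\cdot)(\xi)$ also equals the right hand side of \eqref{eq:duality}.

In matrix form, $\cL_s\Phi=\Phi\widehat\cL_s^{\,\top}$. We exponentiate on each interval on which $\omega$ is constant and multiply. This shows that the mean of $\Phi(\s_t,\{x\})$ equals the mean of $\Phi(\s_0,\xi_t)$ on the event that the dual process, run with $\omega$ reversed in time, is not killed. We may assume that $\s_0\equiv1$ on $V$. The first mean is then the probability of $\{\tau_x>t\}$, because $\phi(\s_t(x))$ has conditional mean zero given $\tau_x\le t$. The second is the probability of no collision, because $\Phi(\s_0,\cdot)\equiv1$.
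\end{proof}

\subsection{East process and dual process: comparison results}
In the true dynamics the zeros are not frozen. The next theorem shows that they may nevertheless be treated as frozen, provided that they are unlikely to be updated. Let $\cG_{x,r}$ be generated by the clocks and coins of the sites whose level exceeds that of $x$ by more than $r$.

\begin{Theorem}[Comparison]\label{th:comparison}
For all $q,\s,x,t$ and all integers $r\ge1$, with $Z=\cZ(\s)$,
\begin{align}
\bbP_\s(\tau_x\le t\mid\cG_{x,r})&\le H_t(x,Z)+\delta(t,r),\label{eq:upper}\\
\bbP_\s(\tau_x\le t)&\ge\bigl(H_t(x,Z)-\delta(t,r)\bigr)\min_y\bbP_\s(\tau_y>t).\label{eq:lower}
\end{align}
The minimum is over the zeros $y\neq x$ in $x+S_r$, and is $1$ if there are none. In particular, letting $r\to\infty$,
\begin{equation}\label{eq:upper2}
\bbP_\s(\tau_x\le t)\le H_t(x,Z).
\end{equation}
\end{Theorem}

Its main consequence is that no large region can be cleared of old zeros.

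\begin{Theorem}[Survival]\label{th:survival}
For every $\e\in(0,1)$ there are $C,n_0,q_0>0$ such that the following holds. If $q\le q_0$, $t\le T_*^{1-\e}$ and $n:=n(t)\ge n_0$, then for every $\s$ and every $x\in\cZ(\s)$
\[
\bbP_\s\bigl(A_t\cap(x+S_{n^CL(t)})=\emptyset\bigr)\le1/n .
\]
\end{Theorem}

Both theorems are proved in Section \ref{sec:core}.

\section{Preliminary results for the low temperature East process}\label{sec:prelim}

Here we make points (i) and (ii) of the introduction precise. The ideas come from \cite{CDG,CMRT,CFM14,CFM16,CoM}. Since we need the estimates in a particular form, we give short proofs.

\subsection{Energy barriers and the range of the dual process}
We use the following result of Chung, Diaconis and Graham \cite{CDG}. Start the one dimensional East process from the filled configuration, with a frozen zero at the boundary. Along a path with at most $k$ zeros at any time, no zero is created at distance more than $2^k-1$ from the boundary.

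\begin{Lemma}\label{lem:range}
For all $t>0$ and all integers $j\ge0$, $N\ge2$,
\begin{align}
\delta(t,2^j)&\le t\,q^{j+1}\,2^{d(j+1)(j+2)},\label{eq:range1}\\
\delta(t,2^N)&\le t\,2^{-F(N)+\theta+6dN}.\label{eq:range2}
\end{align}
\end{Lemma}
\begin{proof}
By Lemma \ref{lem:collision}, $\delta(t,r)$ is the probability of $\{\tau_0\le t\}$ for the East process in $S_r$, started from the filled configuration, with level $r+1$ frozen at $0$. All zeros in $S_r$ are then new. The event $\{\tau_0\le t\}$ requires a zero at level $1$ before time $t$.

Let $r=2^j$. The set of levels which contain a zero follows a legal path of the one dimensional East process. By \cite{CDG}, just after some ring in $S_r$ there are at least $j+1$ zeros. The mean number of rings is $t|S_r|$. So Lemma \ref{lem:new} gives $\delta(t,r)\le t|S_r|^{j+2}q^{j+1}$, which implies \eqref{eq:range1}.

Now let $r=2^N$. We use a version of the erasure algorithm of \cite{CFM14,CFM16}. Call $r+1-|v|$ the \emph{depth} of $v\in S_r$. Given $\eta\subset S_r\setminus\{0\}$, set $\eta_0=\eta\cup\{0\}$. For $g=1,\dots,r$ obtain $\eta_g$ from $\eta_{g-1}$ by erasing simultaneously every $v$ which has depth at most $g$, or satisfies $v\prec v'$ and $|v'-v|\le g$ for some $v'\in\eta_{g-1}$.

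The origin belongs to $\eta_r$ if $\eta=\emptyset$, and does not if $\eta$ contains a site of level $1$. Apply this to the set of zeros of the process. If $\tau_0\le t$, then before time $t$ a legal flip at some site $w\ne0$ changes $\eta_r$. Of the two sets involved in this flip, let $\eta$ be the one containing $w$.

Let $g\le r$ and let $X\subset\eta_0$ contain $w$ and have diameter at most $g$. Call $(X,g)$ \emph{shallow} if all points of $X$ have depth at most $g$. Call it \emph{deep} if they all have depth larger than $g$ and $X$ contains an East neighbor of $w$. We claim that in both cases some point of $\eta_0\setminus X$ is within distance $g$ of $X$.

Suppose not. Then $X$ and its complement do not interact in the first $g$ steps. In the shallow case nothing is left of $X$ after these steps. In the deep case exactly its $\prec$-maximal points are left, and $X\setminus\{w\}$ has the same maximal points. So $\eta_g$, and hence $\eta_r$, does not depend on the presence of $w$, a contradiction.

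We now grow $X$, starting with $g=1$. If $|w|=r$ we take $X=\{w\}$, which is shallow. Otherwise, the flip being legal, we take $X=\{w,w+e_i\}\subset\eta$. As long as $g\le r$ we repeat the following step: if $(X,g)$ is shallow or deep we add to $X$ a point given by the claim, and in every case we double $g$.

The diameter of $X$ remains at most $g$, and a shallow pair remains shallow. A pair which is neither shallow nor deep has a point of depth at most $g$, so it becomes shallow when $g$ is doubled. Thus at most one of the $N+1$ steps adds no point, and at most one adds the origin. We obtain distinct zeros $z_1,\dots,z_{N-1}$, different from $w$, with $|z_i-w|\le2^{i+2}$. Summing over $w$, over the rings at $w$ and over the $z_i$, Lemma \ref{lem:new} yields
\[
\delta(t,r)\le t\,|S_r|\,q^{N-1}\prod_{i=1}^{N-1}2^{d(i+4)}\le t\,q^{N-1}2^{dN^2/2+6dN}.
\]
This is \eqref{eq:range2}.
\end{proof}

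\subsection{Removal of close zeros}
For $w\prec y$ let $c_w^y$ be the indicator that some East neighbor $v\preceq y$ of $w$ is a zero, where $y$ itself counts as a zero. For a finite set $B$ of sites $\prec y$, let $I(B,y)$ be the set of $w$ such that $b\preceq w\prec y$ for some $b\in B$. Let $\gamma(B,y)$ be the smallest constant such that
\begin{equation}\label{eq:poincare}
\pi(\Var_Bf)\le\gamma(B,y)\sum_{w\in I(B,y)}\pi\bigl(c_w^y\Var_wf\bigr)
\end{equation}
for all functions $f$ of the variables in $I(B,y)$. For a general local $f$, \eqref{eq:poincare} then holds conditionally on the other variables. We write $\gamma(x,y)$ when $B=\{x\}$.

\begin{Lemma}\label{lem:pair}
Let $x\prec y$ and $I=\{w:\ x\prec w\prec y\}$. If $\s(y)=0$, then
\[
\bbP_\s(\tau_x>t,\ \tau_y>t)\le\pi(\s_I)^{-1/2}\,e^{-t/\gamma(x,y)},
\]
where $\pi(\s_I)\ge q^{|I|}$ is the equilibrium probability of the restriction of $\s$ to $I$.
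\end{Lemma}
\begin{proof}
The set $\{w\succ x\}\setminus I$ evolves autonomously. Condition on its clocks and coins, and assume $\tau_y>t$. The process in $I$ then has time dependent generators $\cL_s$, reversible with respect to $\pi$, and all constraints, including the one at $x$, are at least $c_w^y$. The conditional probability of $\{\tau_x>t\}$ is the mean of $\exp(-\int_0^tc_x\,ds)$.

Let $f$ be a function on $\{0,1\}^I$. Applying \eqref{eq:poincare} to $f\cdot(\s(x)-p)/\sqrt{pq}$ gives
\[
\pi(f^2)\le\gamma(x,y)\,\pi\bigl(f(-\cL_s+c_x)f\bigr).
\]
So the Feynman--Kac evolution operator has norm at most $e^{-t/\gamma(x,y)}$ on $L^2(\pi)$. We apply it to the constant function $1$ and evaluate at $\s_I$.
\end{proof}

Let $\cK=\{v\in\bbZ^d:\ 0<\max_iv_i\le3\min_iv_i\}$, a cone around the diagonal.

\begin{Lemma}\label{lem:gamma}\
\begin{enumerate}[(i)]
\item If $x\prec y$ and $|y-x|\le2^j$, then $\gamma(x,y)\le(4/q)^j$.
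\item If $y-x\in\cK$ and $|y-x|\le2^N$, where $2\le N\le3\theta$, then
\[
\log_2\gamma(x,y)\le F(N\wedge\theta/d)+C\theta\log N .
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
Since $\pi(\Var_Bf)$ is increasing and subadditive in $B$, we have $\gamma(x,y)\le\gamma(B,y)$ for $x\in B$, and $\gamma(B\cup B',y)\le\gamma(B,y)+\gamma(B',y)$. We claim that, if $b\prec z\prec y$ for all $b\in B$ and $z\in M$, then
\begin{equation}\label{eq:step}
\gamma(B,y)\le\frac2g\Bigl(\gamma(M,y)+\max_{z\in M}\gamma(B,z)\Bigr),\qquad g=1-p^{|M|}.
\end{equation}

Let $G$ be the event that $M$ contains a zero, so that $\pi(G)=g$. We start from the two-block inequality of \cite{CMRT},
\[
\pi(\Var_Bf)\le\pi(\Var_{M\cup B}f)\le\frac2g\,\pi\bigl(\Var_Mf+\one_G\Var_Bf\bigr).
\]
To check it, write $\Var_{M\cup B}f=\pi_B\Var_Mf+\Var_B(\pi_Mf)$ and $\pi_Mf=\pi_M(f\mid G)-g^{-1}\Cov_M(f,\one_G)$. The first term of the last expression has variance at most $g^{-1}\pi_M(\one_G\Var_Bf)$. The square of the second is at most $g^{-1}(1-g)\Var_Mf$.

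We bound $\pi(\Var_Mf)$ by \eqref{eq:poincare}. Next we list $M$ by non-increasing level and split $G$ into the events $G_z$ that $z$ is the first zero in the list. The event $G_z$ does not depend on the variables in $I(B,z)$, and on it $c_w^z\le c_w^y$. Hence
\[
\pi(\one_{G_z}\Var_Bf)\le\gamma(B,z)\sum_{w\in I(B,y)}\pi\bigl(\one_{G_z}c_w^y\Var_wf\bigr).
\]
Summing over $z$ proves \eqref{eq:step}.

(i) We have $\gamma(x,y)=1$ if $|y-x|=1$. The bound follows by induction from \eqref{eq:step}, with $M$ a midpoint of a directed path from $x$ to $y$.

(ii) For $0\le k<N$ let $K_k=\{0,\dots,2^k-1\}^d$, $a_k=(k+1)2^k$ and $b_k=(10N-k)2^k$. Let $\Gamma_k$ be the maximum of $\gamma(y-v-K_k,y)$ over $v\in[a_k,b_k]^d$. By (i), $\log_2\Gamma_0\le C\theta\log N$.

Given $v\in[a_{k+1},b_{k+1}]^d$, split $y-v-K_{k+1}$ into $2^d$ translates of $-K_k$, and let $M=y-\lfloor v/2\rfloor-K_k$. We have $a_{k+1}/2=a_k+2^k$ and $b_{k+1}/2=b_k-2^k$. Therefore $\lfloor v/2\rfloor\in[a_k,b_k]^d$, and for every $z\in M$ each of the $2^d$ cubes has the form $z-v'-K_k$ with $v'\in[a_k,b_k]^d$. Since $g\ge\frac12(1\wedge q2^{dk})$, \eqref{eq:step} gives
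\[
\Gamma_{k+1}\le2^{d+3}\,2^{(\theta-dk)_+}\,\Gamma_k .
\]
As $\sum_{k<N}(\theta-dk)_+\le F(N\wedge\theta/d)+\theta$, every $\Gamma_k$ obeys the required bound.

It remains to see that $v=y-x$ lies in some $[a_k,b_k]^d$. If $\min_iv_i<N$ take $k=0$. Otherwise take $k$ with $N2^k\le\min_iv_i<N2^{k+1}$.
\end{proof}

\begin{Corollary}\label{cor:cube}
There is $C_1=C_1(d)$ with the following property. Suppose that $2\le N\le3\theta$ and $\log_2t\ge F(N\wedge\theta/d)+C_1\theta\log N$. Then, for every translation invariant initial law and every cube $B$ of side $r$,
\[
\bbP(A_t\cap B\ne\emptyset)\le C_1\,r\,2^{-N}.
\]
\end{Corollary}
\begin{proof}
Let $y-x\in\cK$ and $|y-x|\le2^N$. For $C_1$ large, Lemma \ref{lem:gamma} gives $t/\gamma(x,y)\ge\theta2^{d(N+1)}+2^N$. By Lemma \ref{lem:pair}, $x$ and $y$ both belong to $A_t$ with probability at most $e^{-2^N}$.

Let $k=\lfloor2^N/(2dr)\rfloor$, which we may assume positive, and consider the cubes $B+2ri(1,\dots,1)$, $0\le i<k$. Any two sites in different cubes form a pair as above. So at most one of the cubes meets $A_t$, except with probability $2^{2dN}e^{-2^N}$. By translation invariance $\bbP(A_t\cap B\neq\emptyset)\le1/k+2^{2dN}e^{-2^N}$.
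\end{proof}

\section{East process and dual process: proof of Theorems \ref{th:comparison} and \ref{th:survival}}\label{sec:core}

\subsection{Proof of Theorem \ref{th:comparison}}
We freeze the zeros one at a time, starting with the closest. Let $y_1,\dots,y_k$ be the zeros of $\s$ in $(x+S_r)\setminus\{x\}$, listed by non-decreasing level. For $0\le j\le k$ let \emph{process $j$} be the East process in which $y_1,\dots,y_j$ are frozen at $0$, built from the same clocks and coins. Let $\tau^j$ be its first legal ring at $x$, so that $\tau^0=\tau_x$. Let $w_j$ be the probability that $x+W_t$ contains $y_j$ and none of $y_1,\dots,y_{j-1}$. Then
\begin{equation}\label{eq:sumw}
H_t(x,Z)-\delta(t,r)\le\sum_{j=1}^kw_j\le H_t(x,Z).
\end{equation}

Fix $j\ge1$. Let $\cH_j\supset\cG_{x,r}$ be generated by the clocks and coins at the level of $y_j$ and above. It determines the trajectories of processes $j-1$ and $j$ at that level. These trajectories differ only at the site $y_j$, which is always a zero in process $j$, and is a zero at least until $\tau_{y_j}$ in process $j-1$. Here $\tau_{y_j}$ is the same as in the original process, since $y_1,\dots,y_{j-1}$ do not influence $y_j$. All initial zeros $y\succ x$ of lower level are frozen in both processes.

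Conditionally on $\cH_j$, Lemma \ref{lem:collision} therefore applies to both processes, with the same set $V$. A dual path which collides for process $j-1$ also collides for process $j$. A path which collides only for process $j$ touches $y_j$ and none of $y_1,\dots,y_{j-1}$, and there is no such path unless $\tau_{y_j}\le t$. Since the law of the dual process does not depend on the boundary trajectory,
\begin{equation}\label{eq:hybrid}
0\le\bbP_\s(\tau^j\le t\mid\cH_j)-\bbP_\s(\tau^{j-1}\le t\mid\cH_j)\le w_j\,\one_{\{\tau_{y_j}\le t\}} .
\end{equation}
Lemma \ref{lem:collision}, applied to process $k$ conditionally on $\cG_{x,r}$, also gives
\begin{equation}\label{eq:frozen}
\sum_jw_j\le\bbP_\s(\tau^k\le t\mid\cG_{x,r})\le\sum_jw_j+\delta(t,r).
\end{equation}

The first inequality in \eqref{eq:hybrid}, together with \eqref{eq:frozen} and \eqref{eq:sumw}, proves \eqref{eq:upper}. Taking expectations in the second and summing over $j$, we get
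\[
\bbP_\s(\tau_x\le t)\ge\sum_jw_j\,\bbP_\s(\tau_{y_j}>t).
\]
By \eqref{eq:sumw} this proves \eqref{eq:lower}. \qed

\subsection{Old zeros are removed slowly}
The next proposition contains the main argument. The function $H(y,A_s)$ can only decrease with $s$. So a zero which is likely to be removed in a short time window was just as likely to be removed in each of the previous ones, and should not be there. We use this to double the length of the windows repeatedly.

\begin{Proposition}\label{prop:core}
Let $u>0$ and let $\ell,J,m,R$ be positive integers with $R\ge2\ell Jm^3$. Fix $x\in\bbZ^d$ and set
\begin{gather*}
u_k=2^ku,\qquad s_k=m^2(2^k-1)u,\qquad\Lambda=x+S_{2R},\qquad\delta=\delta(u_J,\ell),\\
\cE=12Jm^2\bigl(\delta+|\Lambda|(q+e^{-m/8})\bigr).
\end{gather*}
Suppose that $H_u(y,\cZ(\s))\le1/m$ for all $y\in\cZ(\s)\cap\Lambda$. Then, outside an event of $\bbP_\s$-probability at most $\cE$:
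\begin{enumerate}[(a)]
\item $H_{u_k}(y,A_{s_k})\le1/m$ for all $k<J$ and all $y\in A_{s_k}\cap(x+S_R)$;
\item if $\s(x)=0$, then $A_{s_J}\cap(x+S_R)\ne\emptyset$.
\end{enumerate}
\end{Proposition}
\begin{proof}
We may assume $\cE<1$. Then $m\ge4$ and $\delta+q|S_\ell|\le1/(12m)$. Divide the \emph{block} $[s_k,s_{k+1}]$ into $m^2$ \emph{windows} of length $u_k$. Let $\Lambda_k=x+S_{2R-(k+1)\ell}$, so that
\[
\Lambda_0+S_\ell\subset\Lambda,\qquad\Lambda_{k+1}+S_\ell\subset\Lambda_k,\qquad x+S_R\subset\Lambda_J .
\]
A window of block $k$ starting at time $s$ is \emph{regular} if $\Lambda$ contains no new zero at time $s$, and $H_{u_k}(y,A_s)\le1/m$ for all $y\in A_s\cap\Lambda_k$. This depends only on the past up to time $s$. At the start of a regular window,
\begin{equation}\label{eq:regular}
H_{u_k}(y,\cZ(\s_s))+\delta\le\frac1m+2\delta\le\frac12\qquad\text{for all }y\in\cZ(\s_s)\cap\Lambda_k .
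\end{equation}

\emph{Step 1: all windows are regular.} Consider a regular window of block $k$ starting at $s$, and a site $z\in A_s\cap\Lambda_{k+1}$ with $H_{u_k}(z,A_s)>1/(3m)$. We use the Markov property at time $s$. By \eqref{eq:upper2} and \eqref{eq:regular}, each zero in $z+S_\ell$ has no legal ring in the window with probability at least $1/2$. By \eqref{eq:lower}, $z$ then has a legal ring in the window with probability at least
\[
\frac12\Bigl(\frac1{3m}-\delta\Bigr)\ge\frac1{8m}.
\]

For $z\in\Lambda_{k+1}$ let $B_{k,z}$ be the event that all windows of block $k$ are regular, $z\in A_{s_{k+1}}$ and $H_{u_k}(z,A_{s_{k+1}})>1/(3m)$. On this event, by monotonicity, $H_{u_k}(z,A_s)>1/(3m)$ at the start of each of the $m^2$ windows. Hence
\[
\bbP_\s(B_{k,z})\le\Bigl(1-\frac1{8m}\Bigr)^{m^2}\le e^{-m/8}.
\]

Suppose that no $B_{k,z}$ occurs and that $\Lambda$ contains no new zero at the start of any window. The windows of block $0$ are regular, by assumption and by monotonicity. If those of block $k$ are regular, then \eqref{eq:doubling} gives
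\[
H_{u_{k+1}}(z,A_{s_{k+1}})\le\frac2{3m}+\frac1{12m}\le\frac1m\qquad\text{for all }z\in A_{s_{k+1}}\cap\Lambda_{k+1}.
\]
So the windows of block $k+1$ are regular as well. By Lemma \ref{lem:new}, all $Jm^2$ windows are thus regular except with probability $Jm^2q|\Lambda|+J|\Lambda|e^{-m/8}$. This proves (a).

\emph{Step 2: chains of removals are short.} Consider a regular window of block $k$ starting at $s$, and let $y\in A_s$ satisfy $y+S_{2\ell m}\subset x+S_R$. We claim that, given the past, $y+S_{2\ell m}$ still contains an old zero at the end of the window with probability at least $1-2^{-m}-\delta$.

Walk on $\cZ(\s_s)$ starting from $y_0=y$, always moving from the current zero $z$ to another zero in $z+S_\ell$. Let $y_{i+1}$ be the first zero visited after $y_i$ at distance more than $\ell$ from it, and stop at $y_{m-1}$. All the zeros visited lie in $y+S_{2\ell(m-1)}$, so they are old.

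If the walk gets stuck at some $z$, then by \eqref{eq:upper2} this zero has a legal ring in the window with probability at most $\delta$. Otherwise the level of $y_{i+1}$ exceeds that of $y_i$ by more than $\ell$, so the legal rings at $y_{i+1},\dots,y_{m-1}$ are $\cG_{y_i,\ell}$-measurable. By \eqref{eq:upper} and \eqref{eq:regular}, all of $y_0,\dots,y_{m-1}$ have a legal ring in the window with probability at most $2^{-m}$. This proves the claim.

We start from $x$ and apply the claim in each window in turn. The total displacement is at most $2\ell m\cdot Jm^2\le R$. The probability of a failure in some regular window is at most $Jm^2(2^{-m}+\delta)$. Together with Step 1 this proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{th:survival}}
We first record a choice of parameters which works at all times.

\begin{Lemma}\label{lem:param}
Let $1\le t\le T_*^{1-\e}$. In Proposition \ref{prop:core} take $m=\lceil\theta^2\rceil$ and $u=1/m$, let $J$ be the least integer with $s_J>t$, and let $\ell=2^N$ with $N=\lceil n(t)\rceil+\lceil16/\sqrt\e\rceil$. Fix $C_2\ge9$. For $q$ small enough, the assumption on $H_u$ holds for every $\s$, and
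\[
\delta\le q,\qquad2\ell Jm^3\le\theta^9L(t),\qquad\cE\le q^{\sqrt\e/2}\quad\text{whenever }R\le\theta^{C_2}L(t).
\]
\end{Lemma}
\begin{proof}
The assumption holds because $H_u\le u$. From $s_{J-1}\le t$ we get $J\le\theta^2$ and $u_J\le t$. By \eqref{eq:slope}, $N\le\theta/d$ and $F(N)-F(n(t))\ge8\theta$, so \eqref{eq:range2} gives $\delta\le q$. Finally $e^{-m/8}\le q$, and by \eqref{eq:slope} $q|\Lambda|$ is at most $q^{\sqrt\e}$ times a power of $\theta$.
\end{proof}

\emph{Case 1: $n\ge\theta^{1/3}$.} The theorem follows from Proposition \ref{prop:core}(b) and Lemma \ref{lem:param} with $R=2\ell Jm^3$, since $R\le n^{27}L(t)$ and $\cE\le1/n$.

\emph{Case 2: $n_0\le n<\theta^{1/3}$.} Powers of $\theta$ are now too large an error. We avoid them by applying Proposition \ref{prop:core} once on each time scale $q^{-j}$. Let $N=\lceil n\rceil$, so that $t\le q^{-N}$, and set
\[
a=2^{6dN^2},\quad m=N^2,\quad J=12dN^2,\quad\ell=2^N,\quad R=2\ell Jm^3 .
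\]
Let $\Lambda^*=x+S_{(N+3)R}$. For small $q$ we have $a^2q\le q^{1/2}$ and $q|\Lambda^*|\le q^{1/2}$. By \eqref{eq:range1},
\begin{equation}\label{eq:a}
\delta(s,2^j)\le a\,s\,q^{j+1}\qquad\text{for all }s>0,\ 0\le j\le N .
\end{equation}
We divide time into consecutive \emph{epochs} $j=0,\dots,N$. Epoch $j$ has the duration $s_J$ given by Proposition \ref{prop:core} with $u=q^{-j}/(am)$. This duration is at least $aq^{-j}$, so epoch $N$ ends after time $t$.

Let $E_j$ be the event that, at the start of epoch $j$, the set $\Lambda^*$ contains no new zero and no two zeros $y\prec z$ with $|z-y|\le2^{j-1}$. The event $E_0$ is certain. On $E_j$, two zeros $y\prec z$ in $\Lambda^*$ with $|z-y|\le2^j$ have no zero $w$ with $y\prec w\prec z$, because $w$ would be within $2^{j-1}$ of one of them. The prefactor in Lemma \ref{lem:pair} is then at most $2$. By Lemmas \ref{lem:new} and \ref{lem:gamma}(i),
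\begin{equation}\label{eq:Ej}
\bbP_\s(E_j\setminus E_{j+1})\le q|\Lambda^*|+2|\Lambda^*|^2\exp(-a4^{-N}).
\end{equation}

Suppose that $E_j$ holds and that $x_j\in x+S_{jR}$ is an old zero at the start of epoch $j$, where $x_0=x$. We apply Proposition \ref{prop:core} at that time, with $x_j$ in place of $x$. For $j=0$ its assumption holds because $u\le1/m$. For $j\ge1$ no zero $y\in x_j+S_{2R}$ has another zero in $y+S_{2^{j-1}}$, so \eqref{eq:a} bounds $H_u$ at $y$ by $auq^j=1/m$. Also $\delta\le au_Jq^{N+1}\le a^2q$. Hence there is an old zero $x_{j+1}\in x_j+S_R$ at the end of the epoch, except with probability
\begin{equation}\label{eq:epoch}
12Jm^2\bigl(2q^{1/2}+|\Lambda^*|\,e^{-N^2/8}\bigr).
\end{equation}
Since $|\Lambda^*|\le2^{dN}N^C$, the sum over $j$ of \eqref{eq:Ej} and \eqref{eq:epoch} is at most $1/n$ when $n_0$ is large and $q$ is small. The total displacement is at most $(N+1)R\le n^CL(t)$. \qed

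\section{Proof of Theorems \ref{th:coarsening}, \ref{th:aging} and \ref{th:plateau}}

Since $\tau_0$ is independent of $\s_0(0)$,
\begin{equation}\label{eq:rho}
\rho(t)=\bbP_Q(0\in A_t)+q\,\bbP_Q(\tau_0\le t),\qquad\bbP_Q(0\in A_t)=\alpha\,\bbP_Q(\tau_0>t).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:coarsening}]
Write $L=L(t)$. For $n_0$ large we have $Q(D_0>L)\le1/n$. By Theorem \ref{th:survival} with $x=X_0$, there is an old zero within distance $2n^CL$ of the origin with probability at least $1-2/n$. This gives the upper bound in (i). By translation invariance it also gives, with a larger $C$,
\begin{equation}\label{eq:old}
\bbP_Q(0\in A_t)\ge n^{-C}L^{-d},
\end{equation}
which implies the lower bound in (ii).

For the opposite bounds let $N=\lfloor n-C_1\e^{-1/2}\log n\rfloor$. By \eqref{eq:slope} and the concavity of $F$, Corollary \ref{cor:cube} applies with this $N$. Together with Lemma \ref{lem:new}, it shows that a cube of side $r$ contains a zero at time $t$ with probability at most $n^Cr/L+qr^d$. Recall that $qL^d\le1$. Taking $r=1$ we get the upper bound in (ii). Taking $r=\lceil3n^{-C'}L\rceil$ with $C'$ large we get $\bbP_Q(D_t<n^{-C'}L)\le1/n$, which completes (i).

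The function $\bbP_Q(0\in A_t)$ is non-increasing. By \eqref{eq:old} and \eqref{eq:slope} it is therefore at least $\theta^{-C}q^{1-\sqrt\e}$ for all $t\le T_*^{1-\e}$. This proves the first limit in \eqref{eq:equil}. For $t\ge T_*^{1+\e}$ and small $q$, Corollary \ref{cor:cube} applies with $N=\lceil2\theta\rceil$ and gives $\bbP_Q(0\in A_t)\le Cq^2$. The second limit now follows from \eqref{eq:rho}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:aging}]
Let $r=\lceil n(s)^CL(s)\rceil$, so that $D_s\le r$ with probability tending to one. We use the parameters of Lemma \ref{lem:param} with $t=s$, and we take $x=-r(1,\dots,1)$ and $R=\max(2\ell Jm^3,2dr)$. Then $x+S_R$ contains the ball of radius $r$ around the origin. For $k=J-1$ we have $s_k\le s<s_{k+1}$, and hence $u_k\ge s/(2m^2)\ge s\theta^{-5}$.

By Proposition \ref{prop:core}(a) and Lemma \ref{lem:new}, with probability tending to one $\Lambda$ contains no new zero at time $s$, and
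\[
H_{u_k}(X_s,\cZ(\s_s))\le H_{u_k}(X_s,A_{s_k})+\delta\le1/m+q .
\]
The first limit follows from the Markov property at time $s$ and \eqref{eq:upper2}.

Since $\Pi(s,t)$ decreases with $t$, for the second limit we may take $\kappa$ so small that $t:=s^{1+\kappa}\le T_*^{1-\e/2}$. The function $n(\cdot)$ is convex in $\log t$ and $n(1)=0$, so $n(t)\ge(1+\kappa)n(s)$. By Theorem \ref{th:coarsening}(i), $D_t>D_s$ with probability tending to one. In that case $X_s$ is not a zero at time $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:plateau}]
By Lemmas \ref{lem:pair} and \ref{lem:gamma}(i), for fixed $x\prec y$ with $|y-x|\le2^k$,
\begin{equation}\label{eq:nopair}
\lim_{q\downarrow0}\ \sup_\s\ \bbP_\s\bigl(x,y\in A_{t_k^+}\bigr)=0 .
\end{equation}

(i) By \eqref{eq:nopair} and Lemma \ref{lem:new}, with probability tending to one either $0\notin A_{t_k^+}$ or the origin is the only zero in $S_{2^k}$ at time $t_k^+$. In the second case, by \eqref{eq:upper2} and \eqref{eq:range1}, it has a legal ring before $t_{k+1}^-$ with probability at most $\delta(t_{k+1}^-,2^k)=O(q^\e)$. We conclude by \eqref{eq:rho}.

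(ii) With a positive probability not depending on $q$, the initial zeros in $S_{2^{k+2}}$ are exactly $0$ and $y=2^{k+1}e_1$. On this event \eqref{eq:upper2} and \eqref{eq:range1} show that $0\in A_{t_k^+}$ and $y\in A_{t_{k+1}^+}$ with probability tending to one. By \eqref{eq:nopair} we then have $0\notin A_{t_{k+1}^+}$ with probability tending to one. We conclude again by \eqref{eq:rho}.

(iii) The upper bound follows from \eqref{eq:nopair} applied to the sites $ie_1$, $0\le i\le2^k$. Since $n(t_k^+)\to k+\e$, the lower bound follows from \eqref{eq:old} at the later time $t$ with $n(t)=\max(k+1,n_0)$.
\end{proof}

\section{Extensions}\label{sec:ext}

\subsection{Translation invariant initial laws}
Theorem \ref{th:survival} holds for every initial configuration, and Corollary \ref{cor:cube} for every translation invariant law. So let $Q$ be any translation invariant law, not depending on $q$, under which there is almost surely a zero. Then $Q(D_0>L)\to0$ as $L\to\infty$, and the proofs above give the following, with constants depending on $Q$. Theorem \ref{th:coarsening}(i) holds with the additional error $Q(D_0>L(t))$. Theorem \ref{th:coarsening}(ii), the first limit in \eqref{eq:equil} and Theorem \ref{th:aging} hold as stated. Thus the growth law $L(t)$ is universal: it requires neither a renewal structure nor any mixing property of the initial law.

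\subsection{The density of zeros}
For $d=1$ the two exponents in Theorem \ref{th:coarsening}(ii) would coincide. For $d\ge2$ they differ for a geometric reason: zeros which are incomparable for $\prec$ cannot remove one another, however close they are.

Neither exponent can be improved uniformly over initial conditions with $D_0=O(L(t))$. Indeed, let $\ell\asymp L(t)$ be as in Lemma \ref{lem:param}, so that $\delta(t,\ell)\le q$. Place the zeros either on $(\ell+1)\bbZ^d$ or on all levels divisible by $\ell+1$, and apply a uniform random shift. By \eqref{eq:upper2} each zero survives up to time $t$ with probability at least $1-q$. The density at time $t$ is then of order $L(t)^{-d}$ in the first case and $L(t)^{-1}$ in the second.

For a product initial law we expect the old zeros to form fractal clusters of mutually incomparable sites, so that $\rho(t)=L(t)^{-\zeta+o(1)}$ for some $\zeta$ strictly between $1$ and $d$. We have not proved this. It seems to require removing the logarithmic factor from Theorem \ref{th:survival}, which would also be the first step towards a scaling limit.

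\end{document}
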